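# Galois covers of $p$-power degree: Galois action and the absolute pro-$p$ Grothendieck conjecture

Claude

*Autonomous unpublished manuscript*

**0. Abstract.** We disprove, for every prime $p$, the absolute Grothendieck conjecture for the geometrically pro-$p$ fundamental groups of hyperbolic curves over $p$-adic fields. For all but finitely many types $(g,r)$ we construct uncountably many geometrically distinct curves with the same group. Using the degeneration of Galois covers of degree $p$, we also show that this group does not determine whether a proper curve has good reduction.

**0. Introduction.** Let $X$ be a hyperbolic curve over a finite extension $K$ of $\mathbb Q_p$, and let $\Delta_X$ be the maximal pro-$p$ quotient of its geometric fundamental group. The Galois covers of $X_{\overline K}$ of $p$-power degree, together with the action of $G_K$ on them, are encoded in the *geometrically pro-$p$ fundamental group* $\Pi_X$. This is the quotient of $\pi_1(X)$ which sits in the exact sequence
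$$1\to \Delta_X\to \Pi_X\to G_K\to 1 .$$

Saïdi [Sa] describes the semi-stable reduction of a cover of degree $p$ by degeneration data in characteristic $p$, and shows that these data are compatible with the Galois action. We study the converse question. Does the Galois action on all $p$-covers determine the curve, or at least its semi-stable reduction?

If $K$ and the projection to $G_K$ are given, the answer is yes, by Mochizuki's theorem [Mo]. The *absolute* conjecture predicts that every isomorphism of profinite groups $\Pi_X\simeq\Pi_Y$ comes from an isomorphism of schemes. Replace $\{p\}$ by a set of primes $\Sigma$ containing $p$ and at least one other prime. Then the conjecture is a theorem of Mochizuki and Tsujimura [Mo-Ts], which follows work of Mochizuki [Mo-1] and Lepage [Le].

For $\Sigma=\{p\}$ there are several partial positive results. Hoshi [Ho] reads good reduction from $\Pi_X$ for ordinary proper curves. Porowski [Po] recovers the reduction type of certain once-punctured elliptic curves. Tsujimura [Ts] treats genus $0$ under the assumption that decomposition groups are preserved.

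We show that the conjecture is false for $\Sigma=\{p\}$. It fails first of all for every single curve.

**Theorem (2.2).** *Let $X$ be a hyperbolic curve over a $p$-adic field $K$. Then $\operatorname{Out}(\Pi_X)$ is uncountable, although the scheme $X$ has only finitely many automorphisms. Moreover, there are arbitrarily many pairwise non-isomorphic finite extensions $L/K$ for which the groups $\Pi_{X_L}$ are isomorphic.*

Our main results show that the failure is not just an ambiguity in the base field. Call two curves *geometrically isomorphic* if they become isomorphic as schemes after finite extensions of their base fields.

**Theorem (2.5).** *Let $(g,r)$ be a hyperbolic type. Assume that $r\ge1$ and $(g,r)\ne(0,3),(1,1)$, or that $r=0$ and $g\ge p(p-1)/2$. Then over a suitable $p$-adic field there are uncountably many curves $X$ of type $(g,r)$, no two geometrically isomorphic, whose groups $\Pi_X$ are all isomorphic.*

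**Theorem (3.3).** *For every $p$ there are proper hyperbolic curves $Y_1,Y_2$ over one $p$-adic field such that $\Pi_{Y_1}\simeq\Pi_{Y_2}$, the curve $Y_1$ has good reduction, and $Y_2$ does not have potentially good reduction.*

Thus the second prime cannot be removed from [Mo-Ts], and no criterion for good reduction in terms of the abstract group $\Pi_X$ holds for all proper curves. Type $(0,3)$ has no moduli. For type $(1,1)$ and for the remaining proper genera we do not decide the question of Theorem 2.5.

The proofs remove a moving point $x$ from a fixed curve $Z$. The degeneration of $\mu_p$-torsors provides points which split in no cover of $Z$ of degree $p$. For such a point, the Galois action on the $p$-covers of $Z-\{x\}$ depends, up to an automorphism of $G_K$, only on the class of $x$ in a generalised Jacobian.

Part I contains the group theory that we need. It uses successive approximation, in the tradition of Demushkin, Labute [La], Sonn [So] and Jannsen–Wingberg [Ja-Wi]. Its topological model is the classification of surjections from a surface group by their class in $H_2$ (cf. [Du-Th], and [Gr] for the analogy with $p$-adic fields). Part II treats curves, using the pairing between zero-cycles and Brauer classes that goes back to [Li]. Part III computes semi-stable reductions by the methods of [Ra], [Leh] and [Sa].

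## I. Automorphisms of the Galois group of a $p$-adic field

**1.0.** A $p$-adic field is a finite extension of $\mathbb Q_p$ inside a fixed $\overline{\mathbb Q}_p$. We write $\mu$ for the group of $p$-power roots of unity. All homomorphisms are continuous.

Fix a $p$-adic field $K$ and put $G=G_K$. We use the following notation.

- $\chi:G\to\mathbb Z_p^\times$ is the cyclotomic character.
- $\nu:G\to\mathbb Z_p$ is the unramified character sending Frobenius to $1$.
- $P$ is the wild inertia group, and $T=G/P$.
- $\Phi(P)$ is the Frattini subgroup of $P$, and $A=P/\Phi(P)$.

Let $M$ be a finite $G$-module of $p$-power order and $M^*=\operatorname{Hom}(M,\mu)$. The cup product and $\operatorname{inv}:H^2(G,\mu)\simeq\mathbb Q_p/\mathbb Z_p$ give a perfect pairing between $H^i(G,M)$ and $H^{2-i}(G,M^*)$ ([NSW], Ch. VII).

The group $G$ has finitely many open subgroups of each index. Hence its surjective endomorphisms are bijective, and every open subgroup contains a characteristic open subgroup.

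**1.1. Definition.** An *oriented group* is a profinite group $\Gamma$ with a character $\Gamma\to\mathbb Z_p^\times$, through which it acts on $\mu$. We orient $G$ by $\chi$, and an extension of $\Gamma$ through $\Gamma$. Homomorphisms between oriented groups are required to respect the characters. The *fundamental class* of $f:G\to\Gamma$ is
$$[f]=\operatorname{inv}\circ f^*:H^2(\Gamma,\mu)\to\mathbb Q_p/\mathbb Z_p .$$

**1.2. Lemma.** *Let $1\to M\to E\xrightarrow{q}\Gamma\to1$ be an extension of an oriented group by a finite $\mathbb F_p$-vector space. Assume that the restriction $H^2(E,\mu)\to H^2(M,\mu)$ is zero. Let $g:G\to E$ be a homomorphism and $f':G\to\Gamma$ a surjection with $[f']=[qg]$. Then $f'$ has a lift $g':G\to E$ with $[g']=[g]$.*

**Proof.** Let $G$ act on $M$ through $f'$, and let $\kappa\in H^2(\Gamma,M)$ be the class of $E$. Since $f'$ is onto, any $G$-homomorphism $j:M\to\mu$ is a $\Gamma$-homomorphism. We have
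$$\operatorname{inv}(j_*f'^*\kappa)=[f'](j_*\kappa)=[g](j_*q^*\kappa)=0 .$$
By duality $f'^*\kappa=0$, so $f'$ has a lift $g_0$. The other lifts are the products $zg_0$ with $z\in Z^1(G,M)$.

A class $\beta\in H^2(E,\mu)$ defines an extension $\tilde E$ of $E$ by $\mu$. By hypothesis the preimage $\tilde M$ of $M$ is isomorphic to $\mu\times M$ as a group. It is an extension of $\Gamma$-modules, with a class $d(\beta)\in H^1(\Gamma,M^*)$ which is additive in $\beta$. If $d(\beta)=0$, then $M$ lifts to a normal subgroup of $\tilde E$, so $\beta$ is inflated from $\Gamma$.

Lift $g_0$ and $z$ to continuous maps into $\tilde E$ and $\tilde M$. Comparing the resulting 2-cocycles shows that $(zg_0)^*\beta-g_0^*\beta$ is the image of $z$ under the connecting map of $\tilde M$. Thus, up to a universal sign,
$$[zg_0](\beta)-[g_0](\beta)=\operatorname{inv}\bigl(z\cup f'^*d(\beta)\bigr).\tag{1}$$

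The functional $[g]-[g_0]$ vanishes on inflated classes, so it factors through $d$. The map $f'^*:H^1(\Gamma,M^*)\to H^1(G,M^*)$ is injective. By duality and (1), some $z$ therefore satisfies $[zg_0]=[g]$. ∎

**1.3. Lemma.** *The restriction in 1.2 is zero if $M$ has order $p$. It is also zero if $M$ is central in a closed pro-$p$ subgroup $Q$ of $E$ and $M\subset\Phi(Q)$.*

**Proof.** As $\mu$ is divisible, it suffices to show that $\tilde M$ is abelian. The subgroup $\mu$ is central in $\tilde M$, which settles the first case.

In the second case, take $m\in\tilde M$. The map $\sigma\mapsto\tilde\sigma m\tilde\sigma^{-1}m^{-1}$ is a cocycle $Q\to\mu$. Its $p$-th power is a coboundary, because $m^p\in\mu$. So it is the product of a coboundary and a cocycle with values in $\mu_p$. The latter is a homomorphism, since $Q$ acts trivially on $\mu_p$. Both factors vanish on $M$. ∎

**1.4. Proposition.** *Let $N\subset\Phi(P)\cap\ker\chi$ be a closed normal subgroup of $G$, and let $w:G\to G/N$ be the projection. Every surjection $w':G\to G/N$ with $[w']=[w]$ has the form $w\alpha$ with $\alpha\in\operatorname{Aut}(G)$.*

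**Proof.** Choose closed normal subgroups $N=N_0\supset N_1\supset\cdots$ of $G$ with trivial intersection, such that each $N_i/N_{i+1}$ is a simple $\mathbb F_p[G]$-module. The normal pro-$p$ subgroup $P$ acts trivially on these modules.

By 1.2, and 1.3 with $Q=P/N_{i+1}$, we can lift $w'$ successively to maps $G\to G/N_i$ having the same fundamental class as the projection. Each lift is surjective, because $N_i/N_{i+1}\subset\Phi(P/N_{i+1})$. The limit is a surjective endomorphism of $G$, hence an automorphism. ∎

**1.5. Theorem.** *Assume $\mu_p\subset K$. Let $\Gamma$ be an oriented pro-$p$ group with a homomorphism $\nu_\Gamma:\Gamma\to\mathbb Z_p$. Let $f,f':G\to\Gamma$ be surjections with $\nu_\Gamma f=\nu_\Gamma f'=\nu$ and $[f]=[f']$. Then $f'=f\alpha$ for some $\alpha\in\operatorname{Aut}(G)$.*

**Proof.** Let $\pi:G\to\mathcal G$ be the maximal pro-$p$ quotient. We view $\Gamma$ as a quotient of $\mathcal G$ through $f$.

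*Step 1. The map $f'$ lifts to a surjection $\pi':G\to\mathcal G$ with $[\pi']=[\pi]$.*

Write $\mathcal G$ as the limit of a tower of quotients $\Gamma=\Gamma_0\leftarrow\Gamma_1\leftarrow\cdots$ whose successive kernels have order $p$. Let $\pi_i:G\to\Gamma_i$ be the projections. Suppose that $\pi_i':G\to\Gamma_i$ is a surjective lift of $f'$ with $[\pi_i']=[\pi_i]$. By 1.2 and 1.3 it has a lift $g'$ with $[g']=[\pi_{i+1}]$.

If $g'$ is not surjective, then $\Gamma_{i+1}=\Gamma_i\times\mathbb F_p$, and the second projection $\xi$ satisfies $\xi g'=0$. Identify $\mu_p$ with $\mathbb F_p$, so that $V=H^1(G,\mathbb F_p)$ carries a non-degenerate skew-symmetric form. Let $U$ and $U'$ be the images of $H^1(\Gamma_i,\mathbb F_p)$ under $\pi_i^*$ and $\pi_i'^*$. They are isometric, because $[\pi_i]=[\pi_i']$.

The class $\pi_{i+1}^*\xi$ does not lie in $U$. It is orthogonal to $U$, because $[\pi_{i+1}]=[g']$ and $g'^*\xi=0$. Hence the radical of $U$ has dimension less than $\dim V-\dim U$. The same is then true of $U'$, so there is $z\in U'^\perp$ with $z\notin U'$. The lift $zg'$ is surjective, and by (1) it has the same class as $g'$. We continue in this way and pass to the limit.

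*Step 2. Construction of a larger quotient.*

The kernel $T'$ of $\nu:T\to\mathbb Z_p$ has order prime to $p$, so $A=A^{T'}\times[A,T']$. Let $\pi^\natural:G\to G^\natural$ be the quotient of $G/\Phi(P)$ by $A^{T'}$. The group $B=\ker(\nu:G^\natural\to\mathbb Z_p)$ is an extension of $T'$ by $[A,T']$, so it has no non-trivial pro-$p$ quotient. Put
$$W=\mathcal G\times_{\mathbb Z_p}G^\natural,\qquad w=(\pi,\pi^\natural),\qquad w'=(\pi',\pi^\natural).$$

The image of $\ker\pi'$ in $B$ is a normal subgroup with pro-$p$ quotient, so it is all of $B$. Hence $w'$ is surjective, and likewise $w$.

In the quotient of $G/\Phi(P)$ by $[A,T']$, the preimage of $T'$ is $A^{T'}\times T'$. Dividing by the factor $T'$ leaves a pro-$p$ group into which $A^{T'}$ injects. Therefore $\ker w\subset\Phi(P)$. Also $\ker w\subset\ker\chi$, since $\chi$ factors through $\mathcal G$.

*Step 3. We have $[w']=[w]$.*

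Let $J=\ker(\nu:\mathcal G\to\mathbb Z_p)$. Then $\mu^J$ is a module for $\mathbb Z_p=\mathcal G/J$, hence for $G^\natural$. Since $H^1(B,\mu)=0$ and $J$ commutes with $B$ in $W$, we have $H^2(B,\mu)^J=H^2(B,\mu^J)$.

Let $\beta\in H^2(W,\mu)$. Its restriction to $B$ thus lies in $H^2(B,\mu^J)^{\mathbb Z_p}$. As $\mathbb Z_p$ has cohomological dimension $1$, this restriction extends to a class $\beta_1\in H^2(G^\natural,\mu^J)$. The difference $\beta-\beta_1$ vanishes on $B$. It is therefore inflated from $\mathcal G$, again because $H^1(B,\mu)=0$.

The classes $[w]$ and $[w']$ agree on $\beta_1$ by construction, and on $\beta-\beta_1$ by Step 1.

Now 1.4 gives $\alpha$ with $w'=w\alpha$. Projecting to $\Gamma$ gives $f'=f\alpha$. ∎

**1.6. Proposition.** *Let $K$ be any $p$-adic field. Let $K'/K$ be a finite tame Galois extension containing $\mu_p$, with maximal pro-$p$ extension $K'(p)$. Then uncountably many classes in $\operatorname{Out}(G)$ contain an automorphism inducing the identity on $\operatorname{Gal}(K'(p)/K)$.*

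**Proof.** Put $H=\operatorname{Gal}(\overline K/K'(p))$, $N=H\cap\Phi(P)$ and $W=G/N$. Choose a complement $I$ to $P$ in the inertia group of $K'$. It is procyclic of order prime to $p$, and it lies in $H$.

Decompose the $T$-module $A$ as $\prod_dA_d$, where $d$ is prime to $p$ and $I$ acts on $A_d$ through characters of order $d$. The subgroup $(H\cap P)/N$ of $W$ embeds in $A$. Under this embedding the image of $[P,I]$ is identified with $A_+=\prod_{d>1}A_d$, which we thus regard as a normal subgroup of $W$.

By the conjugacy of complements, all conjugates of $I$ in $W$ lie in $A_+I$ and are conjugate under $A_+$. Since $A_+^I=0$, we obtain $W=A_+\rtimes W_0$, where $W_0$ is the normaliser of $I$.

For $d>1$, choose a positive power $\varphi_d\in T$ of a Frobenius element which is central in $T/I^d$ and acts trivially on $\mu_p$. We claim that it acts non-trivially on $A_d$.

To see this, take a finite simple $\mathbb F_p[T]$-module $M$ on which $I$ acts through characters of order $d$ and $\varphi_d$ acts non-trivially. One obtains such a module by induction from $(I/I^d)\times\overline{\langle\varphi_d\rangle}$. Since $M^I=0$, we have $\operatorname{Hom}_T(A,M)=H^1(G,M)$. This group is non-zero by Tate's Euler characteristic formula, which proves the claim.

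For a set $D$ of such integers $d>1$, define an automorphism $b_D$ of $W$. It acts by $\varphi_d$ on $A_d$ for $d\in D$, and by the identity on $W_0$ and on the other $A_d$. We show that it fixes every $\beta\in H^2(W,\mu)$.

The restriction of $\beta$ to $A_+$ is determined by its commutator pairing $A_+\times A_+\to\mu_p$, which is $W$-equivariant. Distinct $A_d$ are orthogonal for this pairing, and $\varphi_d$ preserves it. So $b_D^*\beta-\beta$ vanishes on $A_+$.

Now $H^1(W_0,\operatorname{Hom}(A_+,\mu))=0$, because $I$ is normal in $W_0$, has order prime to $p$, and has no invariants in this module. Hence $b_D^*\beta-\beta$ is inflated from $W_0$. It also restricts to zero on $W_0$, so it is zero.

By 1.4, $b_D$ lifts to an automorphism $\alpha_D$ of $G$. It induces the identity on $\operatorname{Gal}(K'(p)/K)$ and on $T$. Suppose that $\alpha_D$ and $\alpha_{D'}$ differ by conjugation by $\gamma$. Then $\gamma\in P$, because $T$ has trivial centre. So $\gamma$ acts trivially on $A_+$, and $D=D'$. ∎

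## II. Curves with the same geometrically pro-$p$ fundamental group

**2.1.** For a hyperbolic curve $X/K$, the group $\Delta_X$ has trivial centre. Hence
$$\Pi_X=\operatorname{Aut}(\Delta_X)\times_{\operatorname{Out}(\Delta_X)}G_K .$$
So isomorphisms $\Delta_X\simeq\Delta_Y$ and $G_K\simeq G_L$ which intertwine the outer actions yield an isomorphism $\Pi_X\simeq\Pi_Y$.

We also use that the kernel of $\operatorname{Out}(\Delta_X)\to\operatorname{GL}(\Delta_X^{\rm ab}/p)$ is a pro-$p$ group.

**2.2. Theorem.** *Let $X$ be a hyperbolic curve over a $p$-adic field $K$.*

*(i) The group $\operatorname{Out}(\Pi_X)$ is uncountable.*

*(ii) There are arbitrarily many pairwise non-isomorphic finite extensions $L/K$ with isomorphic groups $\Pi_{X_L}$.*

**Proof.** Let $F/K$ be a finite Galois extension containing $\mu_{4p}$ such that $G_F$ acts trivially on $\Delta_X^{\rm ab}/p$.

(i) Let $K'$ be the maximal tame subextension of $F/K$. The outer action of $G_K$ factors through $\operatorname{Gal}(K'(p)/K)$. By 2.1, the automorphisms in 1.6 lift to $\Pi_X$, and they remain distinct modulo inner automorphisms.

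(ii) The outer action of $G_F$ factors through its maximal pro-$p$ quotient $\Gamma$. Let $n$ be a large power of $p$ and $\pi$ a uniformiser of $F$. For $0<i<n/2$ prime to $p$, let $L_i$ be generated by a root of $t^n+\pi t^i+\pi$.

The different exponent of $L_i/F$ is $n+i-1$, so the $L_i$ are pairwise non-isomorphic. A Galois subextension of degree $p$ would force this exponent to be at least
$$2(p-1)n/p+n/p-1\ \ge\ 3n/2-1 .$$
So there is no such subextension. Consequently $f_i:G_{L_i}\to\Gamma$ is surjective, and $L_i$ and $F$ have the same maximal subfield abelian over $\mathbb Q_p$.

We now use two known facts. Two $p$-adic fields containing $\mu_{4p}$, with the same degree and the same maximal abelian subfield, have isomorphic Galois groups [Ja-Ri]. Any isomorphism of such Galois groups respects $\chi$ and $\nu$ ([Mo-1], Proposition 1.2.1).

Choose isomorphisms $\theta_i:G_{L_1}\to G_{L_i}$. Since $[f_i]=n\operatorname{inv}_F$, we have $[f_i\theta_i]=u_in\operatorname{inv}_F$ for some $u_i\in\mathbb Z_p^\times$. Composing $\theta_i$ with inner automorphisms multiplies $u_i$ by arbitrary elements of the open subgroup $\chi(G_{L_i})=\chi(G_F)$. So for large $n$ we can make as many of the $u_i$ equal as we wish. Apply 1.5 to the corresponding maps $f_i\theta_i$, and then 2.1. ∎

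**2.3.** We now let a point move. Let $F$ be a $p$-adic field containing $\mu_p$. Let $C$ be a smooth, proper, geometrically connected curve over $F$, and $S\subset C(F)$ a finite set. We assume that $Z=C-S$ is hyperbolic and that $G_F$ acts trivially on $H^1(Z_{\overline F},\mathbb F_p)$.

Let $\Gamma_Z$ be the maximal pro-$p$ quotient of the arithmetic fundamental group $\pi_1(Z)$. It inherits $\chi$ and $\nu$ from $G_F$.

For a finite extension $K/F$, a point $x\in Z(K)$ gives three objects:

- a homomorphism $s_x:G_K\to\Gamma_Z$;
- a zero-cycle $(x)=x_*[\operatorname{Spec}K]$ on $Z$;
- a hyperbolic curve $X_x=Z_K-\{x\}$.

**2.3.1. Definition.** The point $x$ is *inert* if $s_x$ is surjective. Equivalently, evaluation $H^1(Z,\mu_p)\to K^\times/K^{\times p}$ at $x$ is injective.

Two points $x,x'\in Z(K)$ are *equivalent* if $(x')-(x)=\operatorname{div}\phi$ for some $\phi\in F(C)^\times$ whose values on $S$ are roots of unity of order prime to $p$.

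**2.3.2. Theorem.** *Let $K/F$ be totally ramified, and let $x,x'\in Z(K)$ be inert and equivalent. Then there is an isomorphism $\Pi_{X_x}\simeq\Pi_{X_{x'}}$ lying over an automorphism of $G_K$. It matches the inertia groups at each $s\in S$, and those at $x$ with those at $x'$.*

**Proof.** The family $Z\times Z-\text{diagonal}\to Z$ defines $\rho:\pi_1(Z)\to\operatorname{Out}(\Delta)$, where $\Delta$ is the pro-$p$ fundamental group of a geometric fibre. A path in $Z_{\overline F}$ identifies $\Delta_{X_x}$ with $\Delta$, respecting the labelled cusps. Under this identification the outer action of $G_K$ is the pull-back of $\rho$ by $x$.

In $\Delta^{\rm ab}/p$, the group $\pi_1(Z)$ acts trivially on the inertia at the moving cusp. It also acts trivially on the quotient by this inertia, which is $H_1(Z_{\overline F},\mathbb F_p)$. So $\rho$ has pro-$p$ image and factors through $\Gamma_Z$. By 2.1 and 1.5 it remains to prove $[s_x]=[s_{x'}]$.

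A class in $H^2(\Gamma_Z,\mu)$ comes from a class with coefficients in some $\mu_{p^k}$. This gives $\beta\in H^2_{\rm et}(Z,\mu_{p^k})$, and the value of $[s_x]$ on our class is $\operatorname{inv}_F(\operatorname{cor}_{K/F}x^*\beta)$.

Apply the reciprocity law to $(\phi)\cup\beta\in H^3(F(C),\mu_{p^k}^{\otimes2})$. It says that the corestrictions to $F$ of the residues at all closed points of $C$ sum to zero ([Ro], Proposition 2.2). At $s\in S$ the residue is zero, because $\phi$ is a $p^k$-th power in the completion. At $z\in Z$ it is $\operatorname{ord}_z(\phi)\,\beta(z)$, up to a sign independent of $z$. Hence $[s_x]=[s_{x'}]$. ∎

**2.3.3. Example.** Take $Z=\mathbb P^1-\{0,1,\infty\}$. If $x,x'\in K$ are inert and
$$N_{K/F}(x)=N_{K/F}(x'),\qquad N_{K/F}(1-x)=N_{K/F}(1-x'),$$
then $\mathbb P^1_K-\{0,1,\infty,x\}$ and $\mathbb P^1_K-\{0,1,\infty,x'\}$ have isomorphic groups $\Pi$. Here $\phi$ is the quotient of the two characteristic polynomials.

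**2.3.4. Passage to proper curves.** Fix an inert point $x$ and a geometric $\mathbb Z/p\mathbb Z$-cover of $X_x$ whose compactification has genus at least $2$. It corresponds to a subgroup $\Delta'\subset\Delta_{X_x}$.

Choose an open subgroup $H\subset\Pi_{X_x}$ with $H\cap\Delta_{X_x}=\Delta'$. After shrinking $H$, we may assume that its image $G_{K'}$ is characteristic in $G_K$. Then $H$ defines a curve over $K'$, with smooth compactification $Y_x$. The group $\Pi_{Y_x}$ is the quotient of $H$ by the closed normal subgroup generated by its cuspidal inertia groups.

For $x'$ as in 2.3.2, transport $H$ to $\Pi_{X_{x'}}$. We obtain a proper curve $Y_{x'}$ over the same field $K'$, with $\Pi_{Y_x}\simeq\Pi_{Y_{x'}}$. Geometrically it is a $\mathbb Z/p\mathbb Z$-cover of $C$ branched at the corresponding points. The isomorphism persists over every $K''$ for which $G_{K''}$ is characteristic in $G_{K'}$.

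If $C=\mathbb P^1$, the two covers have the same Kummer exponents, up to a common unit. Indeed, the canonical inertia generators generate $\Delta^{\rm ab}$ subject to the single relation that their sum is zero. An isomorphism matching the inertia groups must therefore multiply all of them by the same unit.

**2.4.** We turn to the existence of inert points. Let $\pi$ be a uniformiser of $F$ and $\zeta$ a primitive $p$-th root of unity. Put $\lambda=\zeta-1$ and $\varepsilon=v_F(\lambda^p)$, which is a multiple of $p$. From now on $K=F(\pi^{1/n})$, with $n\ge2$ prime to $p$. In particular $F^\times/F^{\times p}\to K^\times/K^{\times p}$ is injective.

**2.4.1. Lemma.** *Let $b\in K$ have valuation $\ell$, where $0<\ell<n\varepsilon$, $p\nmid\ell$ and $n\nmid\ell$. Then $a(1+b)\notin K^{\times p}$ for every $a\in F^\times$.*

**Proof.** Suppose that $a(1+b)\in K^{\times p}$. Then $p\mid v_F(a)$. After multiplying $a$ by a $p$-th power from $F$, we may assume that $a$ is a principal unit and that $v_F(a-1)$ is either at least $\varepsilon$ or prime to $p$. Since $n\nmid\ell$,
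$$v_K\bigl(a(1+b)-1\bigr)=\min\bigl(\ell,\ nv_F(a-1)\bigr).$$
This number is less than $n\varepsilon$ and prime to $p$. That is impossible for a $p$-th power. ∎

**2.4.2. Proposition.** *For every hyperbolic type there are a curve $Z/F$ of that type as in 2.3, a field $K$ as above, and uncountably many inert points of $Z(K)$ which are all equivalent.*

**Proof.** In each genus $h$ there is a smooth proper curve of $p$-rank $0$ over a finite field ([Fa-Ge], Theorem 2.3, for $h\ge2$). Lift it to a smooth curve $\mathcal C$ over the integers of a $p$-adic field $F$, with a set $S$ of disjoint sections of the required size. Let $\eta$ be the generic point of the special fibre.

After enlarging $F$, each of the finitely many non-zero classes of $H^1(Z_{\overline F},\mu_p)$ is represented by a function $u\in F(C)^\times$. We use Epp's theorem [Ep] and the classification of Kummer extensions of degree $p$ of a discretely valued field ([Hy]; cf. [Ra], [Sa]). After a further enlargement, we may take $u$ to be a unit at $\eta$ of the form
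$$u=1+cw,\qquad c\in\mathcal O_F,\quad p\mid v_F(c),\quad w\in\mathcal O_{\mathcal C,\eta},$$
where either $v_F(c)<\varepsilon$ and $d\overline w\neq0$, or $v_F(c)=\varepsilon$. In the second case the cover is unramified at $\eta$.

The second case does not occur. In that case $\overline u=1$. Write $\operatorname{div}u=\sum_{s\in S}n_ss+pD$ and specialise to the special fibre. Since the sections are disjoint, we get $p\mid n_s$ for all $s$. By purity the cover is then étale over $\mathcal C$. It is therefore geometrically trivial, as the $p$-rank is $0$. This is a contradiction.

Enlarge the residue field if necessary. Choose a rational point of the special fibre, outside $S$, at which every $w$ is regular, every $u$ is a unit, and no $d\overline w$ vanishes. Let $t\in F(C)$ be a local coordinate there, so that the completed local ring is $\mathcal O_F[[t]]$.

Let $x\in Z(K)$ lie in this residue disc, with $v_K(t(x))=1$. Then
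$$u(x)=u|_{t=0}\cdot(1+b),\qquad v_K(b)=nv_F(c)+1 .$$
Every class of $H^1(Z,\mu_p)$ is represented by some $a$ or $au$ with $a\in F^\times$. So $x$ is inert, by 2.4.1. Moreover $x$ generates $K$, so $(x)$ is a closed point of degree $n$.

Take $n\ge|S|+h+1$. By Riemann–Roch there is a non-constant $\psi\in F(C)$ which vanishes on $S$ and has polar divisor $(x)$. The function $1/\psi$ is a local analytic coordinate on $C(K)$ at $x$. So for each small $a\in F$ there is a point $x_a\in Z(K)$ near $x$ with $1/\psi(x_a)=a$.

We still have $v_K(t(x_a))=1$, so $x_a$ is inert and of degree $n$. As $\psi$ has degree $n$, it follows that $\operatorname{div}(1-a\psi)=(x_a)-(x)$. Finally, $1-a\psi$ takes the value $1$ on $S$. ∎

**2.5. Theorem.** *Let $(g,r)$ be a hyperbolic type. Assume that $r\ge1$ and $(g,r)\ne(0,3),(1,1)$, or that $r=0$ and $g\ge p(p-1)/2$. Over a suitable $p$-adic field there are uncountably many curves of type $(g,r)$, no two geometrically isomorphic, with isomorphic groups $\Pi$.*

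**Proof.** Suppose $r\ge1$. Then $(g,r-1)$ is hyperbolic. By 2.4.2 and 2.3.2, the curves $X_{x_a}$ have isomorphic groups.

Suppose $r=0$. Write
$$g=ph+(p-1)(k-2)/2,\qquad h\ge1,\quad k\ge2 .$$
For $p=2$, take $h=1$ and $k=2g-2$. For odd $p$, take $1\le h\le(p-1)/2$ with $h\equiv g \pmod{(p-1)/2}$.

Apply 2.4.2 with $Z$ of type $(h,k-1)$. There is a geometric $\mathbb Z/p\mathbb Z$-cover of $C$ branched at all $k$ points of $S\cup\{x\}$, since $k$ is even when $p=2$. It has genus $g$. By 2.3.4 we obtain curves $Y_{x_a}$ over a single field, with isomorphic groups.

It remains to see that each geometric isomorphism class contains only finitely many of our curves. An isomorphism of $p$-adic fields is $\mathbb Q_p$-linear. So such a class consists of finitely many conjugate curves over $\overline{\mathbb Q}_p$. A hyperbolic curve has finitely many automorphisms, so it arises from only finitely many points of $Z$ by either construction. ∎

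## III. Semi-stable reduction

**3.1.** We recall how components appear in the reduction of a curve $y^p=g(\tau)$ of genus at least $2$ (cf. [Ra], [Leh], [Sa]). Suppose that a substitution $\tau=\tau_0+\varrho\sigma$ turns $g$ into a $p$-th power times $1+\lambda^pR(\sigma)$. Suppose also that $R$ is integral and reduces to a polynomial $\overline R$ of degree $d$ prime to $p$.

Remove the $p$-th power and put $y=1+\lambda v$. The equation reduces to
$$v^p-v=\overline R(\sigma),$$
a curve of genus $(p-1)(d-1)/2$. If $d\ge2$, it is the normalisation of a component of the stable reduction. Disjoint discs give distinct components.

**3.2. Lemma.** *For every $p$ there are an integer $m\ge3$ prime to $p$, units $u_1,\dots,u_m$ of $\overline{\mathbb Q}_p$, and positive integers $a_1,\dots,a_m,b$ prime to $p$ whose sum is divisible by $p$, such that $f(\tau)=\prod(1-u_i\tau)^{a_i}$ has the following properties.*

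*(a) The elements $1/\overline u_i$ are affinely independent over $\mathbb F_p$.*

*(b) For some $h\in1+\tau\mathbb Z[\tau]$ and some unit $c$, we have $f/h^p\equiv1+c\tau^m \pmod{\tau^{m+1}}$.*

*(c) For all but finitely many $\xi\in\overline{\mathbb F}_p$, the form $d\log\bigl(\overline f\,(1-\xi\tau)^b\bigr)$ has at least two zeros on $\mathbb A^1$. These are simple if $p$ is odd, and double if $p=2$.*

**Proof.** Put $Q=\prod(1-\overline u_i\tau)$. Once (a) and (b) hold, we have $d\log\overline f=m\overline c\,\tau^{m-1}d\tau/Q$. The zeros in (c) are then those of
$$R_\xi=m\overline c\,\tau^{m-1}(1-\xi\tau)-b\xi Q .$$

*Case $p=2$.* Take $m=5$, $a_i=b=1$, $h=1+\tau$ and $f=h^2+\tau^5$. The reduction $1+\tau^2+\tau^5$ is irreducible, so Frobenius permutes its roots cyclically. The affine relations among them form a proper submodule of the sum-zero subspace of $\mathbb F_2^5$. This subspace is irreducible under a 5-cycle, which proves (a). Finally $R_\xi=\tau^4+\xi\tau^2+\xi$ is the square of a separable quadratic when $\xi\ne0$.

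*Case $p=3$.* Take $m=5$, $a_i=b=1$, $h=1$ and $f=1-\tau^5$. Property (a) holds because the fifth cyclotomic polynomial is irreducible modulo $3$. Here $R_\xi=\tau^4-\xi$.

*Case $p\ge5$.* Choose a positive integer $a$ such that $-a(a+2)$ is a non-square modulo $p$. This is possible, since the $p-2$ non-zero Legendre symbols of these numbers sum to $\pm1$. Take $m=3$, $h=1$, $b\equiv-a-2$ and
$$(a_1,a_2,a_3)=(1,1,a),\qquad u_{1,2}=-a\pm\sqrt{-a(a+2)},\qquad u_3=2 .$$

Then $\sum a_iu_i=\sum a_iu_i^2=0$. By the Vandermonde determinant $\sum a_iu_i^3$ is a unit, which gives (b).

The affine $\mathbb F_p$-line through $1/\overline u_1$ and $1/\overline u_2$ meets $\mathbb F_p$ only in $-1/(2a+2)$. This differs from $1/2$ because $a\not\equiv-2$, which gives (a).

Write $Q=\sum q_i\tau^i$. For $\xi\ne 0$ the form in (c) has no pole at infinity, so
$$R_\xi=(3\overline c-b\xi q_2)\tau^2-b\xi q_1\tau-b\xi .$$
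Its discriminant is a polynomial in $\xi$ with linear coefficient $12b\overline c\ne0$. This gives (c). ∎

**3.3. Theorem.** *For every $p$ there are proper hyperbolic curves $Y_1,Y_2$ over one $p$-adic field with $\Pi_{Y_1}\simeq\Pi_{Y_2}$, such that $Y_1$ has good reduction and the stable reduction of $Y_2$ has at least two components of positive genus.*

**Proof.** Take the data of 3.2, and a field $F$ containing $\mu_p$ and the $u_i$. Put $t=1/\tau$ and $Z=\mathbb P^1_t-\{u_1,\dots,u_m\}$. Let $K=F(\pi^{1/n})$, with $n>m$ prime to $p$.

*Step 1. Inert points in two residue discs.*

A class in $H^1(Z,\mu_p)$ which does not come from $F^\times$ is represented by $au$, where $a\in F^\times$ and $u=\prod(t-u_i)^{c_i}$. Here $\sum c_i=0$, and not all the $c_i$ are divisible by $p$. For $t_0\in\mathcal O_F$ with $\overline t_0\neq\overline u_i$, we have the expansion with integral coefficients
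$$u(t_0+s)=u(t_0)\Bigl(1+s\sum_i\frac{c_i}{t_0-u_i}+\cdots\Bigr).$$

The coefficient of $s$ is a unit for $t_0=0$, by 3.2(a). It is also a unit for $t_0$ outside finitely many residue classes. After enlarging the residue field of $F$ at the outset, choose $x_0\in\mathcal O_F$ outside these classes, such that 3.2(c) holds for $\xi=\overline x_0$.

By 2.4.1, any $x_1\in K$ with $v_K(x_1)=n\varepsilon-1$ is inert. So is any $x_2\in K$ with $v_K(x_2-x_0)=1$. Fix such a point $x_1$. It generates $K$; let $P_1$ be its minimal polynomial over $F$.

*Step 2. An equivalent point $x_2$.*

Choose roots of unity $\omega_i\in F$ of order prime to $p$ with $\omega_iP_1(u_i)\equiv(u_i-x_0)^n\pmod\pi$. The points $x_0,u_1,\dots,u_m$ are distinct modulo $\pi$. So there is $E\in\mathcal O_F[t]$ of degree at most $m$ with
$$E(x_0)=-1,\qquad \pi E(u_i)=\omega_iP_1(u_i)-(u_i-x_0)^n .$$

The polynomial $P_2=(t-x_0)^n+\pi E(t)$ is Eisenstein in $t-x_0$. At any of its roots, $(t-x_0)^n/\pi$ is a principal unit, hence an $n$-th power. The field generated by a root is thus isomorphic to $K$. So $P_2$ has a root $x_2\in K$, and $v_K(x_2-x_0)=1$.

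The function $P_2/P_1$ has divisor $(x_2)-(x_1)$ and takes the value $\omega_i$ at $u_i$. Hence $x_1$ and $x_2$ are equivalent.

By 2.3.2 and 2.3.4 there are proper curves $Y_1,Y_2$ over a common field, with isomorphic groups $\Pi$, which are given geometrically by
$$Y_j:\quad y^p=f(\tau)(1-x_j\tau)^b .$$
They have genus $(p-1)(m-1)/2\ge2$. By 2.3.4 we may assume that both have stable reduction over this field.

*Step 3. The reduction of $Y_1$.*

Put $\tau=\varrho\sigma$ with $\varrho^m=\lambda^p$. Since $v_K(\varrho)=n\varepsilon/m>1$, the element $x_1\varrho/\lambda^p$ lies in the maximal ideal. By 3.2(b), the criterion of 3.1 applies with $\overline R=\overline c\,\sigma^m$. The resulting component has genus $(p-1)(m-1)/2$, which is the genus of $Y_1$. So $Y_1$ has good reduction.

*Step 4. The reduction of $Y_2$.*

Let $g=f(\tau)(1-x_2\tau)^b$, and let $\overline\tau_0$ be one of the zeros in 3.2(c). For a lift $\tau_0$, write $g(\tau_0+s)=\sum g_is^i$. The coefficient $g_0$ is a unit.

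If $p$ is odd, Hensel's lemma gives a lift with $g_1=0$. Then $g_2$ is a unit, and 3.1 applies with $d=2$ and $\varrho^2=\lambda^p$.

If $p=2$, regard $g_1^2-4g_0g_2$ as a polynomial in $\tau_0$. Its reduction is non-zero and vanishes at $\overline\tau_0$, so it has a root lifting $\overline\tau_0$. For this lift,
$$g=g_0(1+\gamma s)^2+g_3s^3+\cdots,\qquad \gamma^2=g_2/g_0 .$$
Here $\gamma$ is integral. The coefficient $g_3$ is a unit, because the zero is exactly double. So 3.1 applies with $d=3$ and $\varrho^3=\lambda^2$.

In both cases every zero gives a component of positive genus. There are at least two zeros, and they lie in distinct residue discs. ∎

**3.4. Example.** For $p=2$ the two curves have genus $2$, and are given geometrically by
$$y^2=\bigl((1+\tau)^2+\tau^5\bigr)(1-x_j\tau).$$
The first reduces to the smooth curve $v^2+v=\sigma^5$. The second reduces to two supersingular elliptic curves meeting at a point. These two covers of degree $2$ thus have different degeneration data in the sense of [Sa], although their geometrically pro-$2$ fundamental groups are isomorphic.
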